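\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear,round]{natbib}

\newtheorem{Th}{\underline{\bf Theorem}}
\newtheorem{Rem}{\underline{\bf Remark}}
\newtheorem{Lem}{\underline{\bf Lemma}}
\newtheorem{Cor}{\underline{\bf Corollary}}

\def\wh{\widehat}
\def\wt{\widetilde}
\def\trans{^{\rm T}}
\def\pr{\mathrm{pr}}
\def\var{\mathrm{var}}
\def\TV{\mathrm{TV}}
\def\diag{\mathrm{diag}}
\def\halt{\mathrm{halt}}
\def\eps{\varepsilon}
\def\B{{\bf B}}
\def\C{{\bf C}}
\def\D{{\bf D}}
\def\F{{\bf F}}
\def\G{{\bf G}}
\def\M{{\bf M}}
\def\T{{\bf T}}
\def\bb{{\bf b}}
\def\f{{\bf f}}
\def\br{{\bf r}}
\def\bv{{\bf v}}
\def\w{{\bf w}}
\def\1{{\bf 1}}
\def\bmu{{\boldsymbol\mu}}
\def\bnu{{\boldsymbol\nu}}
\def\calF{\mathcal F}
\def\calG{\mathcal G}
\def\calH{\mathcal H}
\def\calL{\mathcal L}
\def\calN{\mathcal N}
\def\calZ{\mathcal Z}

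\begin{document}

\begin{center}
{\LARGE{\bf Covariate balancing for learning observable POMDPs from polynomially many episodes in quasi-polynomial time}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent {\it Abstract:} We use covariate balancing to learn partially observed Markov decision processes (POMDPs) whose observations separate distributions over the hidden state by a factor $\gamma$. Earlier methods for this class need either exponential time or quasi-polynomially many episodes. Our procedure finds a near-optimal policy from polynomially many episodes in quasi-polynomial time, with no condition on the transitions or on which states can be reached. For a fixed design the estimator runs in polynomial time. In particular, hidden Markov models with well conditioned emissions can be learned in polynomial time whatever their transition matrices are. For adaptive designs, the histories on which the balancing equations have no bounded solution show where to explore. We also prove that the filter forgets its prior at the optimal exponential rate, of order $\gamma^2$, which lowers the exponent in the best known running time.
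\end{quotation}

\section{Introduction}

We study how to learn a good sequence of actions, or treatments, when the state of the system is never observed. Our method resembles the balancing principle that \citet{Lee21} developed for categorical and continuous treatments, following \citet{Imai14} and \citet{FanJ21}. Weights that balance a basis for the outcome model remove bias even if they are not the true inverse probability weights, and the outcome model never has to be fitted. We use similar weights for a computational question in reinforcement learning.

Consider a POMDP with $S$ hidden states, $d$ observations, $K$ actions and horizon $H$. In general, learning it takes exponentially many episodes \citep{Krish16}. A standard remedy is to assume $\gamma$-observability: two distributions over states at distance $\Delta$ give distributions over observations at distance at least $\gamma\Delta$. Two kinds of guarantees are known under conditions of this type. \citet{Jin20} and \citet{LiuQ22} need only polynomially many episodes, but they optimize over nonconvex sets of models, for which only exponential time methods are known. \citet{GMR22} avoid this optimization. For accuracy $\eps$, their running time and their number of episodes are both
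\begin{equation}\label{eq:previous}
(dK)^{O\{\min(\gamma^{-4}\lambda,\ \gamma^{-2}\lambda^2)\}},\qquad \lambda=\log\{HSd/(\gamma\eps)\}.
\end{equation}
Under the exponential time hypothesis, quasi-polynomial time is needed even to plan in a known model \citep{GMR23}. The remaining question is whether quasi-polynomial time is compatible with polynomially many episodes. \citet{Cai24} showed that it is if the hidden states are revealed during training. Spectral methods are efficient if the transitions are well conditioned and exploration is easy \citep{Aziz16,Guo16}. To our knowledge the question has been open under observability alone.

Part of the difficulty is already present in hidden Markov models (HMMs), where there are no actions. The polynomial time methods of \citet{Mossel06}, \citet{Hsu12} and \citet{Siddiqi10} have errors that grow with the inverse of a determinant or singular value involving the transitions. Such conditions have been relaxed or removed for a learner who may draw samples conditionally on histories of its choice \citep{Kakade23,LiuA25}.

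We answer the question positively. Our procedure uses a number of episodes that is polynomial in $H,S,d,K,1/\gamma$ and $1/\eps$. Its running time is $(dK)^{O(\gamma^{-2}\lambda)}$ times a polynomial, which improves on both exponents in (\ref{eq:previous}). It returns a model that is accurate for all policies at once, so the rewards may be chosen after the data are collected. For $\gamma$-observable HMMs we obtain polynomial time and polynomial sample size from ordinary samples, with no assumption on the transitions.

The method represents a history by a sequence of weights, each of which balances the indicators of the next observation. All weights for one history are found together by a linear program. We show that any solution gives accurate predictions on average, and that solutions rarely fail to exist unless the policy visits states that the data do not cover. The first property gives an estimator, and the second gives a rule for exploration.

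Several ingredients come from earlier work. Approximate balance with stable weights is due to \citet{Zubi15}, and \citet{Viviano21} balance observed covariates period by period. Using two observations as proxies for a hidden variable goes back to \citet{Miao18} in causal inference and \citet{Tenn20} in policy evaluation. Our moments and telescoping sums are those of \citet{Hsu12} and \citet{Jin20}. Convex programs that prevent coefficients from growing along a sequence were used, with query access to the model, by \citet{LiuA25} and \citet{GLS25}; the latter also solve one linear program across positions. Planning towards the unknown part of a model is the strategy of \citet{Kearns02}, and finite windows started from an exploratory distribution were used by \citet{GMR22}. Errors that compound over the horizon are also the obstacle in problems with linear value functions \citep{GM24,FanC26}, where the state is observed.

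Section \ref{sec:fixed} treats fixed designs, including HMMs, and Section \ref{sec:adapt} treats adaptive designs. Each section first constructs the estimator and then gives its properties. Section \ref{sec:disc} discusses what remains open. The Appendix contains the proofs, which do not rely on any of the results above.

\section{Fixed designs}\label{sec:fixed}

\subsection{Balancing weights and construction of the estimator}

At time $t=1,\dots,H$ of an episode the system is in a hidden state $U_t\in\{1,\dots,S\}$. We observe $X_t\in\{1,\dots,d\}$, drawn from column $U_t$ of a $d\times S$ emission matrix $\G_t$. For $t<H$ we then choose an action $A_t\in\{1,\dots,K\}$, and $U_{t+1}$ is drawn from column $U_t$ of a transition matrix $\T_t(A_t)$. These draws do not otherwise depend on the past, and all the matrices are unknown. It is convenient to add a time $0$ with a single state and a single observation, at which $\T_0(a)$ is the law of $U_1$ for every $a$.

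A policy $\pi$ draws $A_t$ given $(A_0,X_1,\dots,A_{t-1},X_t)$. Choosing one of several policies at random at the start of an episode again defines a policy. We write $P^\pi$ for the law of the trajectory $(A_0,X_1,\dots,A_{H-1},X_H)$, $\bb_t^\pi$ for the law of $U_t$, and $\TV$ for the total variation distance. The process is $\gamma$-observable if
\begin{equation}\label{eq:obs}
\|\G_t(\bb-\bb')\|_1\ge\gamma\|\bb-\bb'\|_1
\end{equation}
for all $t$ and all probability vectors $\bb,\bb'$. For example, if the $S$th singular value of every $\G_t$ is at least $\alpha$, then (\ref{eq:obs}) holds with $\gamma=\alpha/\sqrt S$.

Under (\ref{eq:obs}), every function of the state can be written as $f(U_t)=E\{w(X_t)\mid U_t\}$ with $\|w\|_\infty\le2\|f\|_\infty/\gamma$; see Lemma \ref{lem:dual}. This supplies both things that balancing needs. The indicators of the next observation act as a correct basis for every future outcome, and functions of the current observation form a sufficiently rich model for the weights.

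The data come from a policy $\bar\pi$, called the design, with state laws $\bar\bb_t\equiv\bb_t^{\bar\pi}$. For $0\le t<H$, experiment $(t,a,a')$ follows $\bar\pi$ before time $t$, sets $A_t=a$ and $A_{t+1}=a'$, and records $(X_t,X_{t+1},X_{t+2})$. Variables beyond the horizon are omitted. The probabilities in this experiment define matrices with entries
\begin{align*}
\{\B_t(a)\}_{x',x}&=\pr(X_t=x,\ X_{t+1}=x'),\\
\{\C_{t+1}(a,x',a')\}_{x'',x}&=\pr(X_t=x,\ X_{t+1}=x',\ X_{t+2}=x'').
\end{align*}
We run each of the $HK^2$ experiments $n$ times, and let $\wh\B$ and $\wh\C$ be the empirical frequencies, with $\wh\B_t(a)$ taken from experiment $(t,a,1)$.

A window from $s$ to $t$, where $0\le s\le t<H$, is a sequence
$$z=(a_s,x_{s+1},a_{s+1},\dots,x_t,a_t).$$
Its prefix ending with $a_j$ is denoted by $z_j$. Suppose that we follow the design before time $s$ and then take the actions in $z$. Let $p(z)$ be the probability of seeing the observations in $z$, and let $p(\cdot\mid z)$ be the conditional law of $X_{t+1}$. We want to estimate $p(\cdot\mid z)$, although a long window will typically not occur in the data at all.

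For a given $z$, write $\B_j=\B_j(a_j)$ and $\C_j=\C_j(a_{j-1},x_j,a_j)$. Suppose that weighting episodes by $w_{j-1}(X_{j-1})$ reproduces the population with window $z_{j-1}$. Keeping only the episodes with $X_j=x_j$ then reproduces the population with window $z_j$. Repeating this selection would soon exhaust the sample. We therefore pass to the next experiment, and choose weights $w_j(X_j)$ that balance the indicators of $X_{j+1}$ against the selected sample. This gives the balancing equations
\begin{equation}\label{eq:exact}
\w_s=\1,\qquad \B_j\w_j=\C_j\w_{j-1},\quad j=s+1,\dots,t.
\end{equation}
Solving their empirical versions one at a time with a pseudo-inverse is essentially the spectral method, and is unstable when $\B_j$ has small singular values. Regularizing each step separately gives no obvious remedy, because the weights may grow by a constant factor at every step. Instead we solve for all weights together, and solve again whenever the window is extended.

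Fix rational constants $R\ge1$ and $\kappa\in(0,1)$. By induction on $t-s$ we define the balanced windows, their predictions $\wh p(\cdot\mid z)$, and the fitted probabilities
$$q(z_s)=1,\qquad q(z_j)=q(z_{j-1})\,\wh p(x_j\mid z_{j-1}).$$
We set $q(z_j)=0$ if $z_{j-1}$ is not balanced. A window $z$ is {\it balanced} if all its proper prefixes are balanced and there are $\w_{s+1},\dots,\w_t\in\mathbb R^d$ such that, with $\w_s=\1$,
\begin{equation}\label{eq:bal}
\|\w_j\|_\infty\le Rq(z_j),\qquad
\|\wh\B_j\w_j-\wh\C_j\w_{j-1}\|_1\le3\kappa Rq(z_{j-1}),\qquad j=s+1,\dots,t.
\end{equation}
In that case we select a solution by a fixed rule and normalize the positive part of $\wh\B_t\w_t$ to a probability vector, using the uniform vector if the positive part is zero. We obtain $\wh p(\cdot\mid z)$ by rounding this, within total variation distance $\kappa$, to a probability vector whose entries are multiples of $1/\lceil d/\kappa\rceil$.

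\begin{Rem}\label{rem:time}
System (\ref{eq:bal}) is a linear program with $O(Hd)$ variables and constraints. Because of the rounding, its coefficients have polynomial bit length. Solving it for each prefix of $z$, we can decide whether $z$ is balanced and compute $\wh p(\cdot\mid z)$ in polynomial time.
\end{Rem}

A local policy $\sigma$ starting at $s$ draws each $a_j$, $j\ge s$, given only $(a_s,x_{s+1},\dots,x_j)$. We identify it with the policy that follows the design before time $s$ and $\sigma$ afterwards. Let $\sigma(z)$ be the product of its action probabilities along $z$, so that $z$ occurs with probability $\sigma(z)p(z)$. The fitted process $Q_s^\sigma$ draws its actions from $\sigma$. After each action it examines the window $z$ generated since time $s$. It halts if $z$ is not balanced, and otherwise draws the next observation from $\wh p(\cdot\mid z)$. Every policy is a local policy starting at $0$, and our estimator of $P^\pi$ is $Q_0^\pi$.

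\subsection{Finite sample properties}

The results of this subsection are proved in Appendix \ref{app:fixed}. They use two conditions.
\begin{description}
\item[A0.] The process satisfies (\ref{eq:obs}) for some $\gamma\in(0,1]$.
\item[A1.] In each matrix $\wh\B_t(a)-\B_t(a)$ and $\wh\C_{t+1}(a,x',a')-\C_{t+1}(a,x',a')$, the absolute values of the entries sum to at most $\kappa$.
\end{description}
Condition A0 is the only assumption on the model. Condition A1 holds with probability at least $1-\delta$ as soon as
\begin{equation}\label{eq:n}
n\ge\kappa^{-2}\{2d^3+4\log(HK^2/\delta)\}.
\end{equation}
Let $\calZ_{s,t}$ be the set of balanced windows from $s$ to $t$, and define
$$
\eta\equiv\frac{10HSd\,\kappa R}{\gamma},\qquad
\Gamma(\pi)\equiv\sum_{t=0}^{H-1}\sum_u\frac{b_t^\pi(u)}{\bar b_t(u)+\kappa/S}.
$$
The quantity $\Gamma(\pi)$ measures the lack of overlap between $\pi$ and the design. It compares laws of single hidden states, and can be small even if the two policies produce entirely different histories.

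\begin{Lem}\label{lem:local}
Under Conditions A0 and A1, the following hold for all $0\le s\le t<H$ and every local policy $\sigma$ starting at $s$:
\begin{align}
\sum_{z\in\calZ_{s,t}}\sigma(z)p(z)\,\TV\{\wh p(\cdot\mid z),p(\cdot\mid z)\}&\le\eta,\label{eq:sound}\\
Q_s^\sigma(\halt)&\le\frac{2\Gamma(\sigma)}{\gamma R}.\label{eq:complete}
\end{align}
\end{Lem}

Inequality (\ref{eq:sound}) is a robustness property of the kind found by \citet{Lee21}. It holds for whichever solution of (\ref{eq:bal}) is selected, however far that solution is from a true likelihood ratio, and it requires no overlap. Overlap enters only in (\ref{eq:complete}), which concerns the existence of a solution.

\begin{Th}\label{th:fixed}
Under Conditions A0 and A1, every policy $\pi$ satisfies
$$
\TV(Q_0^\pi,P^\pi)\le H\eta+\frac{2\Gamma(\pi)}{\gamma R}.
$$
The bound remains true if halted trajectories are completed in an arbitrary way.
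\end{Th}

When $K=1$ the process is an HMM. There is only one policy, so $\Gamma\le HS$, and the same sequences serve for all experiments.

\begin{Cor}\label{cor:hmm}
Let $\eps,\delta\in(0,1/2)$, and consider any HMM of length $H$ satisfying Condition A0. From
$$O\left[\frac{H^6S^4d^2\{d^3+\log(H/\delta)\}}{\gamma^4\eps^4}\right]$$
independent sequences one can construct, in polynomial time, a distribution that is within total variation distance $\eps$ of the law of $(X_1,\dots,X_H)$ with probability at least $1-\delta$. This distribution can be sampled from and evaluated in polynomial time.
\end{Cor}

The transition matrices in Corollary \ref{cor:hmm} may vary with time and may be singular or nearly singular. States may have arbitrarily small probabilities.

\section{Adaptive designs}\label{sec:adapt}

\subsection{Balancing weights and construction of the design}

We now let the learner choose its policy in each episode. No design with good overlap is given, so one has to be found. Lemma \ref{lem:local} suggests looking for a policy under which the fitted process often halts, since such a policy must visit poorly covered states. Optimizing over complete histories would take exponential time, so we restrict the memory of the fitted process.

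Fix an integer $L\ge1$, and let $Z_t$ be the window of the trajectory from $\max(0,t-L)$ to $t$. The finite memory process $\wt Q^\pi$ draws its actions from $\pi$. After action $A_t$ it halts if $Z_t$ is not balanced, and otherwise draws $X_{t+1}$ from $\wh p(\cdot\mid Z_t)$. This is a fully observed Markov decision process whose state consists of the last $L$ actions and observations. Hence its halting probability, or any sum of rewards, can be maximized over all policies by backward induction.

Let $\eps,\delta\in(0,1/2)$. We take $S$ and $\gamma$ as known, and $\gamma$ and $\eps$ as rational. The tuning constants are
\begin{equation}\label{eq:tune}
R=\frac{64HN^2}{\gamma\eps},\qquad
\phi=\frac{\eps}{12H^2SR},\qquad
\kappa=\frac{\gamma\eps\phi}{120H^4SdR},\qquad
L=\left\lceil\frac{48}{\gamma^2}\log\frac1\phi\right\rceil,
\end{equation}
where $N$ is the least positive integer for which these values satisfy
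\begin{equation}\label{eq:N}
N>HS\log_2(3NS/\kappa).
\end{equation}
Since $1/\kappa$ is a constant multiple of $N^4H^8S^2d\gamma^{-3}\eps^{-4}$, we have $N=O(HS\lambda)$ and $L=O(\gamma^{-2}\lambda)$, with $\lambda$ as in (\ref{eq:previous}). Let $n$ be the least integer satisfying (\ref{eq:n}) with $\delta/N$ in place of $\delta$.

Let $\pi_1$ always take action $1$. Round $m=1,\dots,N$ of the procedure has three steps.
\begin{description}
\item[Step 1.] Take as design the uniform mixture of $\pi_1,\dots,\pi_m$. Run each experiment $n$ times with new episodes, and solve (\ref{eq:bal}) for all windows with $t-s\le L$.
\item[Step 2.] Find a policy $\pi^*$ that maximizes $\wt Q^\pi(\halt)$. If the maximum is at most $\eps/2$, stop and return $\wt Q$.
\item[Step 3.] For each $s=0,\dots,H-1$, use backward induction to find a local policy $\sigma_s$ that maximizes the probability that $Q_s^\sigma$ halts by time $\min(s+L,H-1)$. After that time $\sigma_s$ takes action $1$. Let $\pi_{m+1}$ follow $\pi^*$ with probability $1/2$ and each $\sigma_s$ with probability $1/(2H)$.
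\end{description}
The local policies are needed because every window restarts from the design. A window produced by $\pi^*$ may be unbalanced because of what its actions do in states that the design visits and $\pi^*$ does not.

\subsection{Finite sample properties}

The proofs for this subsection are in Appendix \ref{app:adapt}. We first bound the effect of restarting the filter from a wrong prior.

\begin{Lem}\label{lem:forget}
Assume Condition A0. Let $\bb$ and $\bb'$ be two laws for $U_{s+1}$ with $\bb\le\bb'/\phi$ entrywise, where $\phi>0$. Let $U_{s+1}\sim\bb$, and generate $X_{s+1},A_{s+1},\dots,X_{s+L},A_{s+L}$, each action being drawn given the preceding terms of this sequence. Let $\bb_L$ and $\bb_L'$ be the posterior laws of $U_{s+L+1}$ computed from the priors $\bb$ and $\bb'$. Then
$$E\{\TV(\bb_L,\bb_L')\}\le\phi^{-1/2}(1-\gamma^2/16)^{L/2}.$$
\end{Lem}

\citet{GMR23} proved exponential forgetting at a rate of order $\gamma^4$, using the square root of the Kullback--Leibler divergence as a potential. We keep the square root but apply it to the exterior product of the two filters, an object used in filter stability by \citet{Atar97}.

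\begin{Rem}
The order $\gamma^2$ cannot be improved. Take two states that never change, with binary observations of means $(1\pm\gamma)/2$. Let $\bb$ be a point mass and $\bb'$ uniform. If $p_1,p_2$ are the two laws of $L$ observations, then by the Cauchy--Schwarz inequality
$$E\{\TV(\bb_L,\bb_L')\}=\sum\frac{p_1p_2}{p_1+p_2}\ge\frac12\left(\sum\sqrt{p_1p_2}\right)^2=\frac{(1-\gamma^2)^L}2.$$
\end{Rem}

Lemma \ref{lem:forget} does not apply to a window that starts in a state which the design rarely visits. The next result shows that a trajectory is unlikely to reach such a state without first producing an unbalanced window. Let $\wt P^\pi$ be the law of the true trajectory under $\pi$, halted at the first $t$ for which $Z_t$ is not balanced.

\begin{Th}\label{th:window}
Assume Conditions A0 and A1. For any design, any $L\ge1$, any $0<\phi\le1/(RS)$ and every policy $\pi$,
$$
\TV(\wt Q^\pi,\wt P^\pi)\le H^2\zeta,\qquad
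\zeta\equiv\phi^{-1/2}e^{-\gamma^2L/32}+RS\phi+H\eta/\phi.
$$
\end{Th}

The bound does not involve $\Gamma(\pi)$. Thus the fitted process can be trusted until it halts, even in early rounds when the design is poor. This leads to the main result.

\begin{Th}\label{th:main}
Assume Condition A0. With probability at least $1-\delta$, the procedure stops within $N$ rounds and returns $\wt Q$ such that
$$\sup_\pi\TV(\wt Q^\pi,P^\pi)\le\eps,$$
where the supremum is over all history dependent policies. The number of episodes is at most
$$NHK^2n=\wt O\left(H^{26}S^{13}d^5K^2\gamma^{-6}\eps^{-8}\right),$$
where $\wt O$ hides powers of $\log\{HSdK/(\gamma\eps\delta)\}$. The running time is $(dK)^L$ times a polynomial in $H,S,d,K,1/\gamma,1/\eps$ and $\log(1/\delta)$, with $L=O[\gamma^{-2}\log\{HSd/(\gamma\eps)\}]$.
\end{Th}

\begin{Cor}\label{cor:policy}
On the event of Theorem \ref{th:main}, the following holds for all reward functions $r_t(A_{t-1},X_t)\in[0,1]$, $t=1,\dots,H$. A policy that maximizes the expected total reward in $\wt Q$, with no reward after halting, is within $2H\eps$ of optimal in the true process. It can be computed within the same time bound.
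\end{Cor}

Running the procedure with $\eps/(2H)$ in place of $\eps$ therefore gives an $\eps$-optimal policy. The number of episodes is polynomial in all parameters, including $1/\gamma$. The time is quasi-polynomial when $\gamma$ is fixed or inverse polylogarithmic.

\section{Discussion}\label{sec:disc}

We have shown that observable POMDPs can be learned with polynomially many episodes in quasi-polynomial time, and observable HMMs in polynomial time. In both cases the gain comes from balancing a basis for future outcomes instead of estimating the transitions and emissions, which need not be identifiable. In \citet{Lee21}, solvability of the balancing equations is a regularity condition. Here it is checked for each history, and its failures direct the collection of new data.

The results have limitations. We have not optimized the polynomials, which are much larger than those of the exponential time methods, and we make no claim about practical performance. In particular we do not attain the dependence $\eps^{-2}$ of \citet{LiuQ22}. The fitted process is a predictor, and is not itself a POMDP with $S$ states. The exponent in our running time is of order $\gamma^{-2}$, while the conditional lower bound of \citet{GMR23} has exponent of order $\gamma^{-1}$. Since Lemma \ref{lem:forget} is sharp, a faster rate of forgetting cannot close this gap.

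Finally, (\ref{eq:obs}) implies $S\le d$. If the state is revealed only by several future observations, their indicators still form a basis for the outcomes, but functions of one current observation may be too poor a model for the weights. It would be interesting to know when a sufficiently rich model can then be found efficiently.

\newpage
\section*{Appendix}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{A.\arabic{subsection}}

\subsection{Fixed designs: derivations}\label{app:fixed}

\subsubsection{Auxiliary results}

\begin{Lem}\label{lem:dual}
Under Condition A0, $\|\bv\|_1\le(2/\gamma)\|\G_t\bv\|_1$ for all $\bv\in\mathbb R^S$. Moreover, every $\f\in\mathbb R^S$ equals $\G_t\trans\w$ for some $\w$ with $\|\w\|_\infty\le(2/\gamma)\|\f\|_\infty$.
\end{Lem}

\begin{proof}
If all entries of $\bv$ have the same sign, then $\|\G_t\bv\|_1=\|\bv\|_1$. Otherwise write $\bv=\alpha\bb-\beta\bb'$, where $\alpha,\beta>0$ and $\bb,\bb'$ are probability vectors with disjoint supports. Since
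$$\bv=\tfrac12(\alpha+\beta)(\bb-\bb')+\tfrac12(\alpha-\beta)(\bb+\bb'),$$
condition (\ref{eq:obs}) gives $\|\G_t\bv\|_1\ge\gamma(\alpha+\beta)-|\alpha-\beta|$. Also $\|\G_t\bv\|_1\ge|\1\trans\G_t\bv|=|\alpha-\beta|$. Adding the two inequalities proves the first claim.

It follows that $\G_t\bv\mapsto\f\trans\bv$ is a well defined linear functional on the range of $\G_t$, with norm at most $(2/\gamma)\|\f\|_\infty$ with respect to $\|\cdot\|_1$. A Hahn--Banach extension to $\mathbb R^d$ gives $\w$.
\end{proof}

\begin{Lem}\label{lem:couple}
Consider two processes that use the same policy and the same halting rule, a function of the observed trajectory. If they have not halted by time $t$, they draw $X_{t+1}$ from history dependent laws $p_t$ and $\wh p_t$, respectively. Let $P_*$ and $Q$ be the laws of their trajectories, and let $P$ be the law of the first process without halting. Then
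\begin{align*}
\TV(Q,P_*)&\le\sum_tE_{P_*}\{I(\text{not halted by time }t)\,\TV(\wh p_t,p_t)\},\\
\TV(Q,P)&\le\TV(Q,P_*)+Q(\halt).
\end{align*}
The second bound also holds if, on its left side, the halted trajectories of $Q$ are completed arbitrarily.
\end{Lem}

\begin{proof}
While the two trajectories agree, give them the same action and couple their next observations maximally. The probability that they first differ at $X_{t+1}$ is at most the $t$th summand. This proves the first bound. For the second, couple $Q$ and $P_*$ maximally and continue the first process after it halts. If the coupled trajectories agree and the second does not halt, then the complete trajectories agree.
\end{proof}

\begin{proof}[Proof that (\ref{eq:n}) suffices for Condition A1]
Each experiment has at most $d^3$ outcomes. By the Cauchy--Schwarz inequality, the $\ell_1$ error of its empirical law has mean at most $(d^3/n)^{1/2}$. Changing one episode changes this error by at most $2/n$. By McDiarmid's inequality and a union bound, with probability at least $1-\delta$ all $HK^2$ errors are at most
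$$(d^3/n)^{1/2}+\{2\log(HK^2/\delta)/n\}^{1/2}\le\kappa.$$
Each matrix in Condition A1 is a marginal or a slice of one of these error arrays.
\end{proof}

\subsubsection{Accuracy and existence of the balancing weights}

For a window $z$ from $s$ to $t$, let $\D_j(x)$ be the diagonal matrix formed from row $x$ of $\G_j$, and put
$$\M_j=\T_j(a_j)\D_j(x_j),\qquad \F_j=\T_j(a_j)\,\diag(\bar\bb_j)\,\G_j\trans.$$
Summing over the hidden states in the definitions of $\B_j$ and $\C_j$ gives
\begin{equation}\label{eq:factor}
\B_j=\G_{j+1}\F_j,\qquad \C_j=\G_{j+1}\M_j\F_{j-1}.
\end{equation}
Define the unnormalized filter by
$$\bmu(z_s)=\T_s(a_s)\bar\bb_s=\F_s\1,\qquad\bmu(z_j)=\M_j\bmu(z_{j-1}).$$
Then $p(z)=\|\bmu(z)\|_1$ and $p(z)p(\cdot\mid z)=\G_{t+1}\bmu(z)$. None of $\G_j$, $\T_j(a)$ and $\M_j$ increases the $\ell_1$ norm. For any weights with $\w_s=\1$, write
$$\br_j=\F_j\w_j-\M_j\F_{j-1}\w_{j-1}$$
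for their imbalance on the hidden states. Suppose that $\|\w_j\|_\infty\le Rq(z_j)$ for all $j$, which is automatic for $j=s$. By (\ref{eq:factor}), Condition A1 and $q(z_j)\le q(z_{j-1})$,
\begin{equation}\label{eq:noise}
\|(\wh\B_j\w_j-\wh\C_j\w_{j-1})-\G_{j+1}\br_j\|_1\le2\kappa Rq(z_{j-1}).
\end{equation}

\begin{proof}[Proof of (\ref{eq:sound}) in Lemma \ref{lem:local}]
Let $z$ be balanced, and let $\w_s,\dots,\w_t$ be its selected weights. By (\ref{eq:bal}), (\ref{eq:noise}) and Lemma \ref{lem:dual},
$$\|\br_j\|_\infty\le\|\br_j\|_1\le10\kappa Rq(z_{j-1})/\gamma.$$
Although $\br_j$ depends on all of $z$, this bound depends only on $z_{j-1}$. Telescoping gives
$$\F_t\w_t-\bmu(z)=\sum_{j=s+1}^t\M_t\cdots\M_{j+1}\br_j,$$
where an empty product is the identity. The matrices $\M_j$ have nonnegative entries, so
\begin{equation}\label{eq:tele}
\|\F_t\w_t-\bmu(z)\|_1\le\frac{10\kappa R}{\gamma}\sum_{j=s+1}^tq(z_{j-1})\,\1\trans\M_t\cdots\M_{j+1}\1.
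\end{equation}

Multiply the $j$th summand by $\sigma(z)$ and sum over all windows from $s$ to $t$. The $u$th entry of $\1\trans\M_t\cdots\M_{j+1}$ is the probability of $x_{j+1},\dots,x_t$ when $U_{j+1}=u$ and the actions in $z$ are taken. Summing over the continuations of $z_j$ therefore gives one for each $u$, and $S$ in total. Summing over $a_j$ and $x_j$ gives a further factor $d$. Finally, $\sum\sigma(z_{j-1})q(z_{j-1})\le1$, because $\sigma(z_{j-1})q(z_{j-1})$ is the probability that $Q_s^\sigma$ generates $z_{j-1}$. Hence each summand of (\ref{eq:tele}) contributes at most $Sd$.

Define $\Delta(z)=\|\F_t\w_t-\bmu(z)\|_1+\kappa Rq(z)+\kappa p(z)$. We have shown that
\begin{equation}\label{eq:Delta}
\sum_{z\in\calZ_{s,t}}\sigma(z)\Delta(z)\le\frac{10\kappa R}{\gamma}(H-1)Sd+\kappa R+\kappa\le\eta.
\end{equation}

Let $\bv=\G_{t+1}\bmu(z)$, let $\wh\bv$ be the positive part of $\wh\B_t\w_t$, and let $\wh\bv^\circ$ be its normalization. Since $\bv\ge0$, Condition A1 and (\ref{eq:factor}) give
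$$\|\wh\bv-\bv\|_1\le\|\wh\B_t\w_t-\bv\|_1\le\kappa Rq(z)+\|\F_t\w_t-\bmu(z)\|_1.$$
Moreover,
$$\|p(z)\wh\bv^\circ-\bv\|_1\le\big|\,\|\bv\|_1-\|\wh\bv\|_1\big|+\|\wh\bv-\bv\|_1\le2\|\wh\bv-\bv\|_1.$$
Allowing for the rounding, we obtain $p(z)\TV\{\wh p(\cdot\mid z),p(\cdot\mid z)\}\le\Delta(z)$. Now (\ref{eq:sound}) follows from (\ref{eq:Delta}).
\end{proof}

\begin{proof}[Proof of (\ref{eq:complete}) in Lemma \ref{lem:local}]
Put $\bnu_j=\D_j(x_j)\bmu(z_{j-1})$, so that $\bmu(z_j)=\T_j(a_j)\bnu_j$, and put $\rho_j=\gamma Rq(z_j)/2$. Suppose that the proper prefixes of $z$ are balanced and that
\begin{equation}\label{eq:ratio}
\nu_j(u)\le\rho_j\{\bar b_j(u)+\kappa/S\}\qquad\text{for all }u\text{ and all }s<j\le t.
\end{equation}
We claim that $z$ is then balanced.

Let $f_j(u)=\min\{\nu_j(u)/\bar b_j(u),\rho_j\}$, with $f_j(u)=0$ if $\bar b_j(u)=0$. By (\ref{eq:ratio}),
$$0\le\nu_j(u)-\bar b_j(u)f_j(u)\le\rho_j\kappa/S.$$
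Lemma \ref{lem:dual} provides $\w_j$ with $\G_j\trans\w_j=\f_j$ and $\|\w_j\|_\infty\le Rq(z_j)$. For these weights,
$$\|\F_j\w_j-\bmu(z_j)\|_1\le\|\diag(\bar\bb_j)\f_j-\bnu_j\|_1\le\rho_j\kappa\le\kappa Rq(z_j)/2,$$
while $\F_s\w_s=\bmu(z_s)$. Since $\bmu(z_j)=\M_j\bmu(z_{j-1})$, it follows that $\|\br_j\|_1\le\kappa Rq(z_{j-1})$. Together with (\ref{eq:noise}) this gives (\ref{eq:bal}) and proves the claim.

Consequently, if $Q_s^\sigma$ halts, it has generated a prefix $z_j$ that violates (\ref{eq:ratio}) at some $u$. For fixed $j$ and $u$, this has probability
$$
\sum_{z_j\text{ violating}}\sigma(z_j)q(z_j)
\le\frac{2}{\gamma R}\,\frac{\sum_{z_j}\sigma(z_j)\nu_j(u)}{\bar b_j(u)+\kappa/S}
=\frac{2}{\gamma R}\,\frac{b_j^\sigma(u)}{\bar b_j(u)+\kappa/S}.
$$
Summing over $j$ and $u$ completes the proof.
\end{proof}

We record two consequences of (\ref{eq:sound}). Compare $Q_s^\sigma$ with the true process under $\sigma$, observed from action $A_s$ on and halted by the same rule. By Lemma \ref{lem:couple}, their laws up to and including $A_t$ are within total variation distance $(t-s)\eta$. Hence
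\begin{align}
\sum_{z\in\calZ_{s,t}}\sigma(z)\{q(z)-p(z)\}_+&\le(H-1)\eta,\label{eq:qp}\\
P^\sigma(\text{the window from $s$ to $t$ is not balanced})&\le Q_s^\sigma(\text{halt by time }t)+H\eta.\label{eq:truehalt}
\end{align}

\begin{proof}[Proof of Theorem \ref{th:fixed} and Corollary \ref{cor:hmm}]
For $s=0$, $p(\cdot\mid z)$ is the true law of the next observation given the whole history. The theorem thus follows from Lemmas \ref{lem:local} and \ref{lem:couple}.

For the corollary take $R=4HS/(\gamma\eps)$ and $\kappa=\gamma^2\eps^2/(80H^3S^2d)$. Since $\Gamma\le HS$, each term in Theorem \ref{th:fixed} is at most $\eps/2$. The union bound behind (\ref{eq:n}) does not require the experiments to be independent of each other, so $n$ sequences suffice. Complete halted sequences with independent uniform symbols. Every conditional probability of the resulting distribution is computable in polynomial time by Remark \ref{rem:time}.
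\end{proof}

\subsection{Adaptive designs: derivations}\label{app:adapt}

\subsubsection{Forgetting of the prior}

\begin{proof}[Proof of Lemma \ref{lem:forget}]
For nonnegative vectors $\bmu,\bmu'$ define
$$W(\bmu,\bmu')=\frac12\sum_{u,u'}|\mu(u)\mu'(u')-\mu(u')\mu'(u)|.$$
By the triangle inequality, applying the same transition matrix to both vectors does not increase $W$. Fix an emission matrix $\G$, with diagonal matrices $\D(x)$. We show that, whenever $\bmu\le\bmu'/\phi$,
\begin{equation}\label{eq:contract}
\Lambda\equiv\sum_xW\{\D(x)\bmu,\D(x)\bmu'\}^{1/2}\le(1-\gamma^2/16)^{1/2}\,W(\bmu,\bmu')^{1/2}.
\end{equation}

The case $\bmu'=0$ is trivial, so by homogeneity let $\bmu'$ be a probability vector. Draw $U\sim\bmu'$, and draw $X$ from column $U$ of $\G$. On the support of $\bmu'$ put $f=\mu/\mu'$. For $y\in\mathbb R$ put $I_y=I\{f(U)\le y\}$ and $F_y=E(I_y)$. With $U'$ an independent copy of $U$,
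$$W\equiv W(\bmu,\bmu')=\tfrac12E|f(U)-f(U')|=\int F_y(1-F_y)\,dy=\int\var(I_y)\,dy.$$
Multiplying both vectors by $\D(x)$ leaves their ratio unchanged. The same identity therefore gives
$$\Lambda=E\left[\left\{\int\var(I_y\mid X)\,dy\right\}^{1/2}\right].$$
If $W=0$ then $\Lambda=0$. Otherwise let $J=\{y:1/8<F_y<7/8\}$ and
$$\omega=W^{-1}\int_JF_y(1-F_y)\,dy.$$

First suppose that $\omega\ge1/7$. For $y\in J$, the laws of $U$ given $I_y=1$ and given $I_y=0$ have disjoint supports. By (\ref{eq:obs}), the corresponding laws $p_1,p_0$ of $X$ satisfy $\|p_1-p_0\|_1\ge2\gamma$. Thus
$$E|E(I_y\mid X)-F_y|=F_y(1-F_y)\|p_1-p_0\|_1\ge2\gamma F_y(1-F_y),$$
and so
$$\var\{E(I_y\mid X)\}\ge4\gamma^2F_y^2(1-F_y)^2\ge\tfrac7{16}\gamma^2F_y(1-F_y).$$
By Jensen's inequality and the law of total variance,
$$\Lambda^2\le W-\int\var\{E(I_y\mid X)\}\,dy\le W(1-7\gamma^2\omega/16)\le W(1-\gamma^2/16).$$

Now suppose that $\omega<1/7$. Put $h(u)=\int[I\{f(u)\le y\}-F_y]^2dy$. Then $E\{h(U)\}=W$, so $\nu(u)=\mu'(u)h(u)/W$ defines a probability vector $\bnu$. For every $x$ of positive probability,
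$$\int\var(I_y\mid X=x)\,dy\le E\{h(U)\mid X=x\}=W\,\frac{(\G\bnu)(x)}{(\G\bmu')(x)}.$$
Le Cam's inequality $(\sum\sqrt{pp'})^2\le1-\TV(p,p')^2$ and (\ref{eq:obs}) then give
$$\Lambda^2\le W\Big[\sum_x\{(\G\bnu)(x)(\G\bmu')(x)\}^{1/2}\Big]^2\le W\{1-\gamma^2\TV(\bnu,\bmu')^2\}.$$
Let $\mathcal E$ be the union of the sets $\{f\le y\}$ with $F_y\le1/8$ and the sets $\{f>y\}$ with $F_y\ge7/8$. Each of these two families is finite and nested, so $\mu'(\mathcal E)\le1/4$. If $F_y\le1/8$, then
$$E\{(I_y-F_y)^2I(U\in\mathcal E)\}\ge F_y(1-F_y)^2\ge\tfrac78F_y(1-F_y).$$
By symmetry the same lower bound $\tfrac78F_y(1-F_y)$ holds if $F_y\ge7/8$. Integrating over $y\notin J$ gives $\nu(\mathcal E)\ge\tfrac78(1-\omega)\ge3/4$. Hence $\TV(\bnu,\bmu')\ge1/2$ and $\Lambda^2\le W(1-\gamma^2/4)$. This proves (\ref{eq:contract}).

For a sequence $z$ of $L$ observations and actions, let $\sigma(z)$ be the product of its action probabilities. Put $\bmu_z=\M_{s+L}\cdots\M_{s+1}\bb$, and define $\bmu_z'$ in the same way from $\bb'$. The inequality $\bmu_z\le\bmu_z'/\phi$ holds at every stage. Apply (\ref{eq:contract}) at each observation and the monotonicity of $W$ at each transition. Since $W(\bb,\bb')\le1$, we get
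$$\sum_z\sigma(z)W(\bmu_z,\bmu_z')^{1/2}\le(1-\gamma^2/16)^{L/2}.$$
Moving the sum over $u'$ inside the absolute value in the definition of $W$ shows that
$$W(\bmu_z,\bmu_z')\ge\|\bmu_z\|_1\|\bmu_z'\|_1\TV(\bb_L,\bb_L')\ge\phi\{\|\bmu_z\|_1\TV(\bb_L,\bb_L')\}^2.$$
The lemma follows because $z$ has probability $\sigma(z)\|\bmu_z\|_1$.
\end{proof}

\subsubsection{Accuracy of the finite memory process}

\begin{proof}[Proof of Theorem \ref{th:window}]
All probabilities refer to the true process under $\pi$, with the estimates held fixed. Let $\calH_t=(A_0,X_1,\dots,X_t,A_t)$, and let $\calN_t$ be the event that $Z_0,\dots,Z_t$ are all balanced. This event is determined by $\calH_t$. Define the set of rarely visited states, and the event of entering it, by
$$V_t(a)=\{u:(\T_t(a)\bar\bb_t)(u)<\phi\},\qquad\calL_t=\{U_{t+1}\in V_t(A_t)\}.$$

Fix $t$ and put $s=\max(0,t-L)$. Let $\calG_t$ be the complement of $\calL_s$ if $t>L$, and the sure event if $t\le L$. Let $\bb_t^\circ$ be the conditional law of $U_{t+1}$ given $\calH_t$ and $\calG_t$. Write $\bb(z)=\bmu(z)/p(z)$ and $\xi=\phi^{-1/2}e^{-\gamma^2L/32}$. We claim that $p(Z_t)>0$ almost surely on $\calG_t$, and that
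\begin{align}
E\{I(\calG_t)\psi(Z_t)\}&\le\phi^{-1}\sup_\sigma\sum_z\sigma(z)p(z)\psi(z)\quad\text{for every }\psi\ge0,\label{eq:change}\\
E[I(\calG_t)\TV\{\bb_t^\circ,\bb(Z_t)\}]&\le\xi.\label{eq:xi}
\end{align}
If $t\le L$, then $Z_t=\calH_t$ has law $\pi(z)p(z)$ and $\bb_t^\circ=\bb(Z_t)$, so the claims hold. If $t>L$, condition on $\calH_s$ and $\calG_t$. The conditional law $\bb$ of $U_{s+1}$ vanishes on $V_s(A_s)$, and hence $\bb\le\T_s(A_s)\bar\bb_s/\phi$. The continuation of $\pi$ is a local policy $\sigma$ with first action $A_s$. Thus $Z_t=z$ has conditional probability
$$\sigma(z)\|\M_t\cdots\M_{s+1}\bb\|_1\le\sigma(z)p(z)/\phi.$$
This gives the positivity and (\ref{eq:change}). Lemma \ref{lem:forget} with $\bb'=\T_s(A_s)\bar\bb_s$ gives (\ref{eq:xi}).

We next show that a balanced window puts little posterior mass on rarely visited states. If $z$ is balanced, then entrywise
$$|\F_t\w_t|\le\|\w_t\|_\infty\T_t(a_t)\bar\bb_t\le Rq(z)\,\T_t(a_t)\bar\bb_t.$$
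Since $RS\phi\le1$, the mass that $\bb(z)$ gives to $V_t(a_t)$ is at most
$$\frac{RS\phi\,q(z)+\Delta(z)}{p(z)}\le RS\phi+\frac{\{q(z)-p(z)\}_++\Delta(z)}{p(z)}.$$
Now $\pr(\calN_t\cap\calG_t\cap\calL_t)$ is the expectation of $I(\calN_t\cap\calG_t)$ times the mass that $\bb_t^\circ$ gives to $V_t(A_t)$. We replace $\bb_t^\circ$ by $\bb(Z_t)$ using (\ref{eq:xi}), and then apply (\ref{eq:change}), (\ref{eq:qp}) and (\ref{eq:Delta}). This yields
$$\pr(\calN_t\cap\calG_t\cap\calL_t)\le\xi+RS\phi+H\eta/\phi=\zeta.$$
The event $\calN_t\cap\calG_t^c$ is empty for $t\le L$, and is contained in $\calN_{t-L}\cap\calL_{t-L}$ for $t>L$. By induction on $t$,
$$\pr(\calN_t\cap\calG_t^c)\le t\zeta,\qquad\pr(\calN_t\cap\calL_t)\le(t+1)\zeta.$$

Finally, let $p_t$ be the law of $X_{t+1}$ given $\calH_t$. It is a mixture of $\G_{t+1}\bb_t^\circ$, with weight $\pr(\calG_t\mid\calH_t)$, and of some other law. Also $p(\cdot\mid z)=\G_{t+1}\bb(z)$. By convexity of $\TV$, followed by (\ref{eq:xi}), (\ref{eq:change}) and (\ref{eq:sound}),
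\begin{align*}
E[I(\calN_t)\TV\{p_t,\wh p(\cdot\mid Z_t)\}]
&\le\pr(\calN_t\cap\calG_t^c)+E[I(\calN_t\cap\calG_t)\TV\{\G_{t+1}\bb_t^\circ,\wh p(\cdot\mid Z_t)\}]\\
&\le t\zeta+\xi+\eta/\phi\ \le\ H\zeta.
\end{align*}
Summing over $t=0,\dots,H-1$ and applying Lemma \ref{lem:couple} proves the theorem.
\end{proof}

\subsubsection{Termination and final accuracy}

\begin{Lem}\label{lem:progress}
Assume Condition A0. In any round in which Condition A1 holds,
$$\wt P^{\pi}(\halt)\le\Gamma(\pi)\left\{\frac{2}{\gamma R}\max_s\Gamma(\sigma_s)+H\eta+\kappa\right\}$$
for every policy $\pi$, where the $\sigma_s$ are defined as in Step 3.
\end{Lem}

\begin{proof}
Let $\calF_s$ be the event that the window from $s$ to $\min(s+L,H-1)$ is not balanced. Every extension of an unbalanced window is unbalanced, so halting implies $\calF_s$ for some $s$. By (\ref{eq:truehalt}), the choice of $\sigma_s$ and (\ref{eq:complete}), every local policy $\sigma$ starting at $s$ satisfies
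$$P^\sigma(\calF_s)\le\theta\equiv\frac{2}{\gamma R}\max_{s'}\Gamma(\sigma_{s'})+H\eta.$$

Let $\psi_s(u)$ be the supremum over such $\sigma$ of the probability of $\calF_s$ when the process starts from $U_s=u$. Then $\bar b_s(u)\psi_s(u)\le\theta$ and $\psi_s(u)\le1$, so
$$\{\bar b_s(u)+\kappa/S\}\psi_s(u)\le\theta+\kappa.$$
Given $U_s$ and the trajectory up to $X_s$, the continuation of $\pi$ is a local policy. Therefore $P^\pi(\calF_s)\le\sum_ub_s^\pi(u)\psi_s(u)$. Summing over $s$ gives $\wt P^\pi(\halt)\le\Gamma(\pi)(\theta+\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Each round uses new episodes. By (\ref{eq:n}), applied conditionally on the earlier rounds, Condition A1 holds in all rounds with probability at least $1-\delta$. We work on this event.

With the constants (\ref{eq:tune}) we have $\eta=\eps\phi/(12H^3)$ and $\phi^{-1/2}e^{-\gamma^2L/32}\le\phi$. Each of the three terms of $\zeta$ is thus at most $\eps/(12H^2)$. By Theorem \ref{th:window}, in every round and for every $\pi$,
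\begin{equation}\label{eq:quarter}
\TV(\wt Q^\pi,\wt P^\pi)\le\eps/4.
\end{equation}
If the procedure stops, Lemma \ref{lem:couple} gives $\TV(\wt Q^\pi,P^\pi)\le\eps/4+\eps/2\le\eps$ for every $\pi$.

To show that it stops, put
$$c_t^m(u)=\frac\kappa S+\sum_{i=1}^mb_t^{\pi_i}(u),\qquad
y_m=\sum_{t=0}^{H-1}\sum_u\frac{b_t^{\pi_{m+1}}(u)}{c_t^m(u)}.$$
Consider a round $m\le N$ that reaches Step 3. Its design satisfies $\bar b_t(u)+\kappa/S\ge c_t^m(u)/N$, and so $\Gamma(\pi_{m+1})\le Ny_m$.

Suppose that $y_m\le1$. Since $\Gamma$ is nonnegative and linear in mixtures, $\Gamma(\pi^*)\le2N$ and $\Gamma(\sigma_s)\le2HN$ for all $s$. By (\ref{eq:quarter}) and Lemma \ref{lem:progress},
$$\wt Q^{\pi^*}(\halt)\le\frac\eps4+\frac{8HN^2}{\gamma R}+2N(H\eta+\kappa).$$
The middle term equals $\eps/8$. As $\kappa\le\eta$ and $\phi\le1/(12N)$, the last term is at most $4NH\eta\le N\eps\phi/3\le\eps/8$. The procedure would then have stopped in Step 2, a contradiction. Hence $y_m>1$ in every round that reaches Step 3.

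Let $\Phi_m=\sum_{t=0}^{H-1}\sum_u\log_2c_t^m(u)$. Using $\prod_i(1+x_i)\ge1+\sum_ix_i$ for $x_i\ge0$, every such round satisfies
$$\Phi_{m+1}-\Phi_m\ge\log_2(1+y_m)>1.$$
The sum defining $\Phi_m$ has at most $HS$ terms, and $\kappa/S\le c_t^m(u)\le3N$ for $m\le N+1$. If all $N$ rounds reached Step 3, we would have
$$N<\Phi_{N+1}-\Phi_1\le HS\log_2(3NS/\kappa),$$
contrary to (\ref{eq:N}).

It remains to count episodes and operations. Each round uses $HK^2n$ episodes. We have $N=\wt O(HS)$, $1/\kappa=\wt O(H^{12}S^6d\gamma^{-3}\eps^{-4})$ and $n=\wt O(d^3\kappa^{-2})$, which gives the stated total.

Each round treats at most $H(L+1)K(dK)^L$ windows, each in polynomial time by Remark \ref{rem:time}. The backward inductions in Steps 2 and 3 take polynomial time per window and produce tables of actions. To run $\pi_{m+1}$, we draw one of its components. If that component is a local policy, we draw the earlier policy that it follows before time $s$, and continue recursively. The depth of this recursion is at most $N$, so an episode needs only polynomially many random draws and table lookups. This proves the bound on the running time.
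\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:policy}]
The total reward of a complete or halted trajectory lies in $[0,H]$. By Theorem \ref{th:main}, its expectations under $\wt Q^\pi$ and $P^\pi$ differ by at most $H\eps$ for every $\pi$. Applying this to an optimal policy for the true process and to the maximizer in $\wt Q$ gives the bound $2H\eps$. The maximizer is found by one more backward induction.
\end{proof}

\end{document}
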